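\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\fs}{{\mathfrak S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Par}{{\rm Par}}
\newcommand{\type}{{\rm type}}
\newcommand{\lead}{{\rm in}}
\newcommand{\setp}[2]{\{#1\::\:#2\}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remarks}

\begin{document}

\title[Polyhedral Multiplication and Insertion for Schubert Polynomials]{A Polyhedral Multiplication Rule and an Insertion Procedure for Schubert Polynomials in $k$ Variables}
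\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Products of Schur polynomials in $k$ variables are governed by one polyhedral cone, that of Littlewood-Richardson tableaux, and by one piecewise linear bijection, Schensted insertion. We show that, for every $k$, both structures extend to all Schubert polynomials in $k$ variables. First, there is a finite list of shifted faces of the Littlewood-Richardson cone whose lattice points count all the Schubert structure constants, with no signs and no weights. Second, there is a piecewise affine, monomial preserving bijection which inserts an arbitrary rc-graph into another. It commutes with the crystal operations on rc-graphs at all common ascents, and it specializes to Schensted insertion. The main step is to prove that the multiplicity spaces for Schubert polynomials form finitely generated modules over the tensor product algebra of $GL_k$. The list and the bijection depend on $k$; they are computable, but we do not obtain them in closed form.
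\end{abstract}

\maketitle

\section{Introduction}

The combinatorics of Schubert polynomials is modeled on that of semistandard Young tableaux (SSYT), with rc-graphs in the role of tableaux. Lenart \cite{len} studied the crystal operations on rc-graphs, and ended his paper with the problem which motivates much of the subject: to multiply Schubert polynomials by inserting one rc-graph into another, in a way which generalizes Schensted insertion. In this paper we prove that, for any given number of variables, such an insertion exists and is described by finitely many affine formulas. Its recording objects are ordinary Littlewood-Richardson tableaux, each carrying one of finitely many colors.

Let us fix the notation; for background we refer to \cite{ful,mac}. The Schubert polynomial $\fs_w$ equals $x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ if $w$ is the longest permutation in $S_n$, and the other ones are determined by $\fs_{ws_i}=\partial_i\fs_w$ for $w_i>w_{i+1}$, where $\partial_i$ is the divided difference operator. We fix a positive integer $k$ throughout, and let
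\[S^{(k)}:=\setp{w\in S_\infty}{w_{k+1}<w_{k+2}<\ldots}\,.\]
The polynomials $\fs_w$ with $w\in S^{(k)}$ are a basis of $\bZ[x_1,\ldots,x_k]$, so for $u,v\in S^{(k)}$ we can write
\begin{equation}\label{prod}
\fs_u\,\fs_v=\sum_{w\in S^{(k)}}c_{uv}^w\,\fs_w\,.
\end{equation}
The integers $c_{uv}^w$ are the structure constants of the varieties of flags $V_1\subset\ldots\subset V_k\subset\bC^n$, for all $n$ at once. Every Schubert structure constant arises in this way for some $k$.

Insertion procedures were previously known for special products, such as those given by the formulas of Monk and Pieri \cite{bb,kk}, certain products with a Schur polynomial \cite{kog}, and products with separated descents \cite{hp}. Puzzle rules are known for flag varieties with few steps \cite{bkpt,kzj}. Very recently, nonnegative formulas for all $c_{uv}^w$ were found by Spink and Tewari \cite{st}, by Lam \cite{lam}, and by Hodges and Yin \cite{hy}; the last of these shows that the structure constants are in $\#{\rm P}$. These three formulas are not stated in terms of insertion or of polyhedra, and they involve data whose dimension grows with the permutations even when $k$ is fixed. In the polyhedral direction, Pak and Slonim \cite{ps} and Alexandersson \cite{ale} proved quasi-polynomiality and polynomiality results for the structure constants under stretching of the codes. Results of this kind do not yield a positive count of lattice points (see Remark \ref{rulerem} (1)).

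Our first main result (Theorem \ref{rule}) is such a count: all $c_{uv}^w$ in (\ref{prod}) enumerate the Littlewood-Richardson tableaux on a finite list of shifted faces of the Littlewood-Richardson cone. The second one (Theorem \ref{ins}) is the insertion procedure. In Section 2 we show that rc-graphs, and all powers of the crystal operations on them, are described by linear inequalities and congruences. Section 3 is concerned with the tensor product algebra of $GL_k$. In Section 4 we let this algebra act on Watanabe's multiplicity spaces \cite{wat1,wat2}, which also underlie Lam's rule, and we prove finite generation. The main results are derived in Sections 5 and 6.

We should say plainly what is not achieved. The number of faces and of affine pieces depends on $k$, and we give no bound for it. We do not obtain an insertion algorithm which is explicit, or runs in polynomial time, uniformly in $k$.

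\section{RC-Graphs}

We follow the conventions of \cite{len}. Let $R$ be a finite subset of $\bZ_{>0}\times\bZ_{>0}$, whose elements are called {\em crosses}. Read the rows from top to bottom, each from right to left, and record the letter $i+j-1$ for the cross $(i,j)$. If the result is a reduced word for $w$, then $R$ is an {\em rc-graph} for $w$, and we write $R\in\cR(w)$ and $w=w(R)$. With $x^R:=\prod_{(i,j)\in R}x_i$, we have \cite{bb,bjs}
\begin{equation}\label{bjs}
\fs_w=\sum_{R\in\cR(w)}x^R\,.
\end{equation}

Let $\cR_k$ be the union of the sets $\cR(w)$ for $w\in S^{(k)}$. In the line diagram of $R$, the line starting in row $i$ stays in rows $1,\ldots,i$. The number of crosses which it traverses horizontally is the $i$th entry of ${\rm code}(w)$, and for $w\in S^{(k)}$ this entry vanishes if $i>k$. Call a maximal set of consecutive crosses in a row a {\em run}. Different runs in one row are traversed horizontally by different lines. Hence an element of $\cR_k$ lies in the first $k$ rows, and has at most $k$ runs in each. By listing the endpoints of the runs of each row from left to right, and padding with zeros, we identify $\cR_k$ with a subset of $\bZ^{2k^2}$. We also identify $w\in S^{(k)}$ with $(w_1,\ldots,w_k)\in\bZ^k$.

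A subset of $\bZ^m$ is a {\em Presburger set} if it is defined by a first order formula in $0$, $1$, $+$, $\le$. Equivalently, it is a finite union of sets given by finitely many rational linear inequalities and congruences. We call a map {\em piecewise affine} if its graph is a Presburger set. The domain of such a map has a finite partition into Presburger sets on each of which the map is affine, with rational coefficients \cite{clu}. Compositions and inverses of piecewise affine maps are piecewise affine.

\begin{lem}\label{pres}
The set $\cR_k$ is a Presburger set. The permutation $w(R)$ and the exponent of $x^R$ are piecewise affine functions of $R\in\cR_k$.
\end{lem}
\begin{proof}
Consider any set $R$ of crosses in the first $k$ rows with at most $k$ runs in each. The number of crosses in a row is piecewise affine in the endpoints. A run in row $i$ and columns $a,\ldots,b$ contributes the permutation $s_{i+b-1}\cdots s_{i+a-1}$. This sends $i+a-1$ to $i+b$, sends $t$ to $t-1$ for $i+a\le t\le i+b$, and fixes the other integers. The product $w$ of the letters of $R$ is a composition of at most $k^2$ such maps, so $w_t$ is a piecewise affine function of $(R,t)$. Thus $w\in S^{(k)}$ is a first order condition on $R$. If it holds, then
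\[l(w)=\sum_{i=1}^k\bigl(w_i-1-|\setp{j<i}{w_j<w_i}|\bigr)\]
is piecewise affine as well. Finally, $R$ is an rc-graph if and only if $|R|=l(w)$.
\end{proof}

Next we recall the crystal operations from \cite[Section 3]{len}. Let $1\le r<k$. Read the crosses in rows $r$ and $r+1$ column by column, from left to right, taking the upper one first. Treat those in row $r$ as left parentheses, those in row $r+1$ as right parentheses, and pair them in the usual way. Let $\varphi_r(R)$ and $\varepsilon_r(R)$ be the numbers of unpaired crosses in rows $r$ and $r+1$, respectively. Call a column {\em full} if it has crosses in both rows, and let $c^+$ be the first column to the right of $c$ which is not full.

The operation $\widetilde e_r$ is the inverse chute move which replaces the rightmost unpaired cross $(r+1,c)$ in row $r+1$ by $(r,c^+)$; its value is $\emptyset$ if $\varepsilon_r(R)=0$. Before the move, the positions $(r,c)$, $(r,c^+)$, $(r+1,c^+)$ are empty, and the move does not change the pairing. Likewise, $\widetilde f_r$ applies a chute move to the leftmost unpaired cross in row $r$, and the two operations are mutually inverse. We denote by $e_r$, $f_r$ the usual coplactic operations on words and on SSYT.

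\begin{thm}\label{lenart}\cite[Sections 3--5]{len}
An rc-graph $R$ is determined by its Edelman-Greene tableaux $(\widetilde P(R),\widetilde Q(R))$, and $x^R=x^{\widetilde Q(R)}$. The operations $\widetilde e_r$, $\widetilde f_r$ preserve $\widetilde P$, and act on $\widetilde Q$ as $e_r$, $f_r$. If $w_r<w_{r+1}$, then both of them map $\cR(w)$ to $\cR(w)\cup\{\emptyset\}$.
\end{thm}

Iterating a piecewise affine map a variable number of times usually destroys this property. For the crystal operations it does not.

\begin{lem}\label{powers}
The functions $\varepsilon_r$, $\varphi_r$ on $\cR_k$ are piecewise affine. So is the map $(R,a)\mapsto\widetilde e_r^{\,a}(R)$, defined for $0\le a\le\varepsilon_r(R)$.
\end{lem}
\begin{proof}
For $c\ge0$, let
\[h(c):=|\setp{j\le c}{(r+1,j)\in R}|-|\setp{j\le c}{(r,j)\in R}|\,.\]
Since the number of runs is bounded, $h(c)$ is piecewise affine in $(R,c)$. There is an unpaired cross at $(r+1,c)$ if and only if $h(c)>h(c')$ for all $0\le c'<c$. In this case, it is the $h(c)$th unpaired cross of its row from the left. Hence $\varepsilon_r(R)=\max h$ is piecewise affine. So is $\varphi_r(R)$, which differs from it by the difference of the sizes of the two rows.

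An inverse chute move neither creates nor destroys a full column. Therefore $\widetilde e_r^{\,a}$ replaces $(r+1,c)$ by $(r,c^+)$ for precisely those unpaired crosses which satisfy $h(c)>\varepsilon_r(R)-a$, with $h$ and $c^+$ computed in $R$. This expresses the condition $(i,j)\in\widetilde e_r^{\,a}(R)$ by a first order formula in $i,j,a,R$. The same then holds for the condition $R'=\widetilde e_r^{\,a}(R)$.
\end{proof}

\section{Littlewood-Richardson Tableaux}

Let $\Par$ be the set of partitions with at most $k$ parts. We record a Littlewood-Richardson tableau $T$ of shape $\nu/\lambda$ and content $\mu$, where $\lambda,\mu,\nu\in\Par$, by $\lambda$ and the $k\times k$ matrix whose entry $m_{ij}$ counts the letters $j$ in row $i$. The set $\cL$ of these tableaux then consists of the integer solutions of
\begin{align}
&\lambda_1\ge\ldots\ge\lambda_k\ge0\,,\qquad m_{ij}\ge0\,,\label{lr1}\\
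&\lambda_{i+1}+\sum_{j\le t}m_{i+1,j}\le\lambda_i+\sum_{j<t}m_{ij}\qquad(1\le i<k,\ 1\le t\le k)\,,\label{lr2}\\
&\sum_{i\le t}m_{i,j+1}\le\sum_{i<t}m_{ij}\qquad(1\le j<k,\ 1\le t\le k)\,.\label{lr3}
\end{align}
Thus $\cL$ is a finitely generated monoid under addition, and $\type(T):=(\lambda,\mu,\nu)$ is a linear function of $T$. A {\em face} of $\cL$ is a subset obtained by turning some (possibly none) of these inequalities into equalities. An {\em ideal} is a subset $I$, possibly empty, with $I+\cL\subseteq I$. We need the following standard fact about affine monoids.

\begin{lem}\label{faces}
The complement of an ideal $I$ in $\cL$ is a finite disjoint union of sets $T+F$, where $T\in\cL$ and $F$ is a face.
\end{lem}
\begin{proof}
The ideals satisfy the ascending chain condition, because $\bC[\cL]$ is noetherian. Assume $I\ne\cL$. Choose $T\notin I$ for which the ideal $I_T:=\setp{T'}{T+T'\in I}$ is maximal, and let $F:=\cL\setminus I_T$. If $T'\in F$, then $I_{T+T'}=I_T$ by maximality. It follows that $T'+T''\in F$ if and only if both $T'$ and $T''$ are in $F$.

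Since $F$ is closed under addition, it has an element $T_0$ at which every inequality that is strict somewhere on $F$ is strict. If $T'$ lies in the smallest face containing $T_0$, then $aT_0-T'\in\cL$ for large $a$, whence $T'\in F$. So $F$ is this face.

Now $I\cup(T+\cL)=I\sqcup(T+F)$ is a strictly larger ideal. We repeat the argument with it, and the process stops after finitely many steps.
\end{proof}

Let $G:=GL_k(\bC)$, and let $B$ be its subgroup of upper triangular matrices. For a weakly decreasing $\lambda\in\bZ^k$, let $V_\lambda$ be the irreducible representation with highest weight vector $v_\lambda$, and let $\lambda^*:=(-\lambda_k,\ldots,-\lambda_1)$. Let $A_\lambda$ be the space of functions $g\mapsto\psi(gv_\lambda)$ on $G$, for $\psi\in V_\lambda^*$. Under left translation we have $A_\lambda\cong V_\lambda^*$, and $A_\lambda A_\mu=A_{\lambda+\mu}$. Hence
\[A:=\bigoplus_{\lambda,\mu,\nu\in\Par}A_\lambda\otimes A_\mu\otimes A_{\nu^*}\]
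is a finitely generated algebra, graded by $\Par^3$, on which $G$ acts diagonally. The algebra of invariants $\cA:=A^G$ is the {\em tensor product algebra}. By the Littlewood-Richardson rule, its component of degree $d\in\Par^3$ has dimension $|\setp{T\in\cL}{\type(T)=d}|$.

The next result goes back to Howe, Tan, and Willenbring \cite{htw}; see also \cite{hjltw}. We include a proof for the present conventions.

\begin{prop}\label{initial}
There is a map $\lead$ from the nonzero homogeneous elements of $\cA$ onto $\cL$ with the following properties.\\
\indent{\rm (1)} We have $\type(\lead(f))=\deg f$ and $\lead(ff')=\lead(f)+\lead(f')$.\\
\indent{\rm (2)} If $W$ is a subspace of a homogeneous component, then $|\lead(W\setminus\{0\})|=\dim W$.
\end{prop}
\begin{proof}
Let $f$ have degree $(\lambda,\mu,\nu)$, and set $\overline f(X,Y):=f(X,Y,w_0)$, where $w_0$ is the antidiagonal permutation matrix. The map $f\mapsto\overline f$ is multiplicative, and it is injective by $G$-invariance. The function $\overline f$ is a polynomial in the left justified minors of $X$ and of $Y$, with column degrees $\lambda$ and $\mu$. For $b$ lower triangular, we have
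\[\overline f(bX,bY)=f(X,Y,b^{-1}w_0)=b_{11}^{\nu_1}\cdots b_{kk}^{\nu_k}\,\overline f(X,Y)\,.\]
Hence $\overline f$ is also a polynomial in the top justified minors of the $k\times2k$ matrix $Z:=(X\,|\,Y)$, with row degrees $\nu$.

Order monomials lexicographically, with $z_{11}>z_{12}>\ldots>z_{1,2k}>z_{21}>\ldots$. The leading term of every minor is then its diagonal term. Let $\prod z_{ic}^{a_{ic}}$ be the leading monomial of $\overline f$. The products of justified minors indexed by SSYT are a basis of the algebra generated by these minors, and have distinct leading monomials \cite[Chapter 14]{ms}. Applying this to the two descriptions of $\overline f$, we find that:
\begin{enumerate}
\item[(a)] there is a SSYT with $a_{ic}$ letters $c$ in row $i$, for $1\le c\le 2k$;
\item[(b)] there is a SSYT with $a_{ij}$ letters $i$ in row $j$, for $1\le j\le k$;
\item[(c)] there is a SSYT with $a_{i,k+j}$ letters $i$ in row $j$, for $1\le j\le k$.
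\end{enumerate}
By (a) and (b), the matrix $(a_{ij})_{i,j\le k}$ is diagonal, so its diagonal is $\lambda$. Set $m_{ij}:=a_{i,k+j}$. Then (a) gives (\ref{lr2}), and (c) gives (\ref{lr3}). We define $\lead(f):=(\lambda,m)\in\cL$. Properties (1) and (2) are general properties of leading monomials. Surjectivity follows from (2) and the dimensions of the components of $\cA$.
\end{proof}

\begin{cor}\label{hilb}
Let $M$ be a finitely generated $\cA$-module graded by $\Par^3$. There are finitely many faces $F_s$ of $\cL$ and elements $d_s\in\Par^3$ such that, for all $d$, we have
\[\dim M_d=\sum_s|\setp{T\in F_s}{\type(T)+d_s=d}|\,.\]
\end{cor}
\begin{proof}
By adjoining homogeneous generators one at a time, we filter $M$ with quotients of the form $\cA/J$, shifted by elements of $\Par^3$; here $J$ is a homogeneous ideal. By Proposition \ref{initial}, the values of $\lead$ on $J$ form an ideal $I$ of $\cL$, and $\dim(\cA/J)_d$ is the number of tableaux of type $d$ outside $I$. Now apply Lemma \ref{faces}.
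\end{proof}

\section{Schubert Modules}

We begin by splitting a permutation $w\in S^{(k)}$ into a finite part and a partition. Its {\em pattern} is the permutation $p\in S_k$ with $w_{p_1}>\ldots>w_{p_k}$. Its {\em shape} $\lambda(w)\in\Par$ is given by
\[\lambda(w)_t:=w_{p_t}-(k+1-t)\,.\]
This sets up a bijection from $S^{(k)}$ to $S_k\times\Par$. If $w_1<\ldots<w_k$, then $\fs_w$ is the Schur polynomial $s_{\lambda(w)}(x_1,\ldots,x_k)$.

The columns of the diagram of $w$ are the subsets $C_j:=\setp{i<j}{w_i>w_j}$ of $\{1,\ldots,k\}$. For such a subset $C$, let $\xi_C\in\bigwedge^{|C|}\bC^k$ be the wedge product of the corresponding basis vectors. The {\em Schubert module} $\cS_w$ of Kra\'skiewicz and Pragacz \cite{kp} is the $B$-module generated by $\bigotimes_j\xi_{C_j}$. Its character is $\fs_w$.

The columns $C_1,\ldots,C_k$ only depend on $p$, so we may write $\xi_p:=\xi_{C_1}\otimes\ldots\otimes\xi_{C_k}$. We view $p$ as the matrix sending the $t$th basis vector to the $p_t$th one. For any weakly decreasing $\lambda\in\bZ^k$, let $\cS(p,\lambda)$ be the $B$-module generated by $\xi_p\otimes pv_\lambda$.

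\begin{lem}\label{split}
If $w$ has pattern $p$ and shape $\lambda$, then $\cS_w\cong\cS(p,\lambda)$.
\end{lem}
\begin{proof}
Set $w_{p_{k+1}}:=0$ and $\lambda_{k+1}:=0$. For $j>k$, the column $C_j$ is empty if $w_j>w_{p_1}$, and equals $\{p_1,\ldots,p_t\}$ if $w_{p_t}>w_j>w_{p_{t+1}}$. The latter happens for $w_{p_t}-w_{p_{t+1}}-1=\lambda_t-\lambda_{t+1}$ values of $j$. Up to sign and the order of the factors, $\bigotimes_{j>k}\xi_{C_j}$ is therefore the image under $p$ of the vector $\bigotimes_t\xi_{\{1,\ldots,t\}}^{\otimes(\lambda_t-\lambda_{t+1})}$. This is a highest weight vector, and it generates a copy of $V_\lambda$.
\end{proof}

Let $\rho:=(k-1,\ldots,1,0)$, and let $\bC_\rho$ be the one-dimensional $B$-module of this weight. Given $w\in S^{(k)}$ and $n\ge\max(w_1,\ldots,w_k)$, define $w^\vee\in S^{(k)}$ by $w_i^\vee:=n+1-w_i$ for $i\le k$. If $w$ has pattern $p$ and shape $\nu$, then $w^\vee$ has the reversed pattern $p^\vee:=p_k\ldots p_1$ and the shape $\nu^*+(n-k,\ldots,n-k)$. By Lemma \ref{split}, we have
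\begin{equation}\label{dual}
\cS_w^\vee:=\cS_{w^\vee}\otimes{\det}^{k-n}\cong\cS(p^\vee,\nu^*)\,.
\end{equation}
Since ${\rm code}(w)_i+{\rm code}(w^\vee)_i=n-i$, this is the module denoted by $\cS_{\rho-{\rm code}(w)}$ in \cite{wat1,wat2}. Watanabe proved that $\cS_u\otimes\cS_v$ has a filtration by Schubert modules, and computed the multiplicities as follows.

\begin{thm}\label{wat}\cite{wat1,wat2}
For all $u,v,w\in S^{(k)}$, we have
\[c_{uv}^w=\dim{\rm Hom}_B(\cS_u\otimes\cS_v\otimes\cS_w^\vee,\,\bC_\rho)\,.\]
\end{thm}

Now fix three patterns $p,p',p''$, and let the shapes vary. We define
\[N:=\bigoplus_{\lambda,\mu,\nu\in\Par}\cS(p,\lambda)^*\otimes\cS(p',\mu)^*\otimes\cS((p'')^\vee,\nu^*)^*\otimes\bC_\rho\,,\qquad M(p,p',p''):=N^B\,.\]
By Lemma \ref{split}, (\ref{dual}), and Theorem \ref{wat}, if $u,v,w$ have patterns $p,p',p''$, then
\begin{equation}\label{dimm}
c_{uv}^w=\dim M(p,p',p'')_{(\lambda(u),\lambda(v),\lambda(w))}\,.
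\end{equation}

Invariants of the nonreductive group $B$ need not be finitely generated in general. What helps here is that $N$ is finite over an algebra on which the whole of $G$ acts.

\begin{thm}\label{fg}
The space $M(p,p',p'')$ is a finitely generated graded module over the tensor product algebra $\cA$.
\end{thm}
\begin{proof}
Let $q$ be any pattern. As $\cS(q,\lambda)$ is generated by $\xi_q\otimes qv_\lambda$, its dual embeds in $\bC[B]$, by sending $\psi$ to the function $b\mapsto\psi(b\xi_q\otimes bqv_\lambda)$. This embedding is equivariant for left translation. Every functional on $\cS(q,\lambda)$ extends to $\cS(q,0)\otimes V_\lambda$, where it is a sum of product functionals. Consequently, inside $\bC[B]$ we have
\begin{equation}\label{gen}
\cS(q,\lambda)^*=\cS(q,0)^*\cdot{\rm res}_q(A_\lambda)\,,
\end{equation}
where ${\rm res}_q:\bC[G]\to\bC[B]$ is the $B$-equivariant ring homomorphism given by ${\rm res}_q(f)(b):=f(bq)$. It follows that
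\[{\rm res}_q(A_\mu)\cdot\cS(q,\lambda)^*=\cS(q,\lambda+\mu)^*\,.\]
Applying this to the three factors, we make $N$ into a graded $A$-module with a compatible action of $B$. By (\ref{gen}), it is generated by its component of degree zero, which has finite dimension.

Thus $N$ is a $B$-equivariant coherent sheaf on the affine $G$-variety $Z:={\rm Spec}\,A$. It induces a $G$-equivariant coherent sheaf on $G\times^BZ$, whose space of global sections is the induced module
\[\widehat N:={\rm Ind}_B^G\,N=(\bC[G]\otimes N)^B\,.\]
Since $G$ acts on $Z$, the map $(g,z)\mapsto(gB,gz)$ is an isomorphism from $G\times^BZ$ to $G/B\times Z$. The projection of the latter to $Z$ is projective, so the direct image of our sheaf is coherent. In other words, $\widehat N$ is a finitely generated $A$-module, with a compatible rational action of $G$.

The group $G$ is reductive, so Hilbert's finiteness theorem for modules shows that $\widehat N^G$ is finitely generated over $A^G=\cA$. By Frobenius reciprocity, evaluation at the identity of $G$ is an isomorphism from $\widehat N^G$ to $N^B$. It is $\cA$-linear and preserves degrees, which concludes the proof.
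\end{proof}

\section{Multiplying Schubert Polynomials}

We can now state the multiplication rule.

\begin{thm}\label{rule}
For every triple of patterns $p,p',p''\in S_k$, there is a finite set of colors $\Sigma(p,p',p'')$, together with a face $F_s$ of $\cL$ and a shift $d_s\in\Par^3$ for each color $s$, such that the following holds. For all $u,v,w\in S^{(k)}$ with patterns $p,p',p''$, the structure constant $c_{uv}^w$ is the cardinality of
\[\cQ(u,v,w):=\setp{(s,T)}{s\in\Sigma(p,p',p''),\ T\in F_s,\ \type(T)+d_s=(\lambda(u),\lambda(v),\lambda(w))}\,.\]
\end{thm}
\begin{proof}
By Theorem \ref{fg}, we can apply Corollary \ref{hilb} to $M(p,p',p'')$. The result then follows from (\ref{dimm}).
\end{proof}

From now on, we take the sets $\Sigma(p,p',p'')$ to be disjoint sets of integers. A colored tableau $(s,T)$ then determines $u$, $v$, and $w$.

\begin{exa}
Let $k=2$. The Schubert polynomial of shape $\lambda$ is $s_\lambda$ for the pattern $21$, and $y_\lambda:=x_1^{\lambda_1+1}x_2^{\lambda_2}$ for the pattern $12$. Put $a:=\lambda_1-\lambda_2$ and $b:=\mu_1-\mu_2$. We have $y_\lambda y_\mu=y_{\lambda+\mu+(1,0)}$, and
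\[s_\lambda\,y_\mu=\sum_{t=0}^{\min(a,b)}y_{\lambda+\mu+(-t,t)}+s_{(\lambda_1+\mu_2,\,\lambda_2+\mu_1+1)}\,,\]
where the last term is present only if $a>b$. Up to exchanging the two factors, the complete list of colors is therefore the following.
\[\begin{array}{c|c|c}
(p,p',p'')&F_s&d_s\\ \hline
(21,21,21)&\cL&(0,0,0)\\
(21,12,12)&\cL&(0,0,0)\\
(21,12,21)&m_{11}=m_{22}&((1,0),\,0,\,(1,1))\\
(12,12,12)&m_{21}=0&(0,\,0,\,(1,0))
\end{array}\]
\end{exa}

\begin{rem}\label{rulerem}
(1) Every face is a finite disjoint union of translates of free monoids. Hence, for fixed patterns, the generating function of the $c_{uv}^w$ by shapes is a finite sum of terms $z^{d}/\prod_i(1-z^{\type(T_i)})$ with $T_i\in\cL$, all having coefficient $+1$. This is stronger than being nonnegative and piecewise quasi-polynomial. For instance, $(a-b^2)^2$ has no expression as a sum of such counts, since its zero set is not a Presburger set.

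(2) Richmond \cite{ric} showed that a Schubert intersection number factors as a product of the numbers for a base and a fiber when the dimensions match on both. For the projection to the Grassmannian of $k$-planes, this writes $c_{uv}^w$ as a Littlewood-Richardson coefficient times a constant depending on the patterns, provided that the lengths of the patterns satisfy one linear equation. Theorem \ref{rule} needs no such condition; the price is the appearance of proper faces.
\end{rem}

\section{Insertion}

We let $e_r$ and $f_r$ act on a pair of rc-graphs $(R,R')$ as they act on the concatenation of the row words of $\widetilde Q(R)$ and $\widetilde Q(R')$. Explicitly, put $b:=\max(0,\varepsilon_r(R)-\varphi_r(R'))$. Then $e_r$ can be applied $\varepsilon_r(R,R'):=b+\varepsilon_r(R')$ times, and
\begin{equation}\label{tensor}
e_r^a(R,R')=\bigl(\widetilde e_r^{\,\min(a,b)}(R),\ \widetilde e_r^{\,a-\min(a,b)}(R')\bigr)\,.
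\end{equation}

\begin{thm}\label{ins}
There are bijections
\[\cR(u)\times\cR(v)\longrightarrow\bigsqcup_{w\in S^{(k)}}\cR(w)\times\cQ(u,v,w)\,,\qquad(R,R')\mapsto(R*R',\,Q(R,R'))\,,\]
for all $u,v\in S^{(k)}$, with the following properties.\\
\indent{\rm (1)} We have $x^{R*R'}=x^Rx^{R'}$.\\
\indent{\rm (2)} Together they form a single piecewise affine map on $\cR_k\times\cR_k$, with a piecewise affine inverse.\\
\indent{\rm (3)} If $r<k$ is an ascent of both $u$ and $v$, then applying $e_r$ or $f_r$ to $(R,R')$ corresponds to applying $\widetilde e_r$ or $\widetilde f_r$ to $R*R'$, while keeping $Q(R,R')$ fixed.\\
\indent{\rm (4)} If $u$ and $v$ have no descent other than $k$, then $\widetilde Q(R*R')$ is obtained by Schensted insertion of $\widetilde Q(R')$ into $\widetilde Q(R)$.
\end{thm}

The proof uses the following theorem of Cluckers and Halupczok. It needs an actual Presburger set on each side, so a formula for $c_{uv}^w$ involving signs could not take the place of Theorem \ref{rule}.

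\begin{thm}\label{ch}\cite{ch}
Let $\Gamma\subseteq\bZ^m$, $X\subseteq\Gamma\times\bZ^a$, and $Y\subseteq\Gamma\times\bZ^b$ be Presburger sets. Assume that, for every $\gamma\in\Gamma$, the fibers $X_\gamma$ and $Y_\gamma$ are finite and have the same cardinality. Then there is a piecewise affine bijection from $X$ to $Y$ commuting with the projections to $\Gamma$.
\end{thm}

We also need some standard facts about the crystal graph of words in the letters $1,\ldots,k$, restricted to the operations indexed by a set $J\subseteq\{1,\ldots,k-1\}$; see \cite{bs}. Call an element {\em $J$-highest} if all $e_r$ with $r\in J$ send it to $\emptyset$.
\begin{enumerate}
\item[(C1)] Every connected component has a unique $J$-highest element. If two such elements have the same weight, there is a unique weight preserving isomorphism between their components.
\item[(C2)] The character of a component is the product of Schur polynomials, in the blocks of variables determined by $J$, which is indexed by its highest weight. So the character of a finite union of components determines the number of its $J$-highest elements of each weight.
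\item[(C3)] Let $r_1\ldots r_l$ be a reduced word for the longest element of the subgroup generated by the $s_r$ with $r\in J$. By applying $e_{r_1},\ldots,e_{r_l}$ in turn, each as many times as possible, one reaches the $J$-highest element of the component.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{ins}]
There are finitely many patterns, so we may fix the patterns $p,p'$ of $u,v$. They determine the set $J$ of common ascents $r<k$. Let
\[X:=\bigsqcup_{u,v}\cR(u)\times\cR(v)\,,\qquad Y:=\bigsqcup_{u,v,w}\cR(w)\times\cQ(u,v,w)\,,\]
where $u$ and $v$ have patterns $p$ and $p'$. These are Presburger sets, by Lemma \ref{pres} and the definition of $\cQ(u,v,w)$. On each of them, $u$, $v$, and the exponent $\alpha$ of the associated monomial are piecewise affine functions.

Let $r\in J$. Then $\partial_r$ annihilates $\fs_u\fs_v$. Applying it to (\ref{prod}), we see that $w_r<w_{r+1}$ whenever $\cQ(u,v,w)\ne\emptyset$. By Theorem \ref{lenart}, the operations indexed by $J$ therefore act on both $X$ and $Y$, where on $Y$ they only affect the rc-graph. They preserve $u$ and $v$, and every connected component is isomorphic to a component of the restricted crystal graph of words.

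For given $u$ and $v$, the corresponding parts of $X$ and $Y$ are finite, and both have character $\fs_u\fs_v$, by (\ref{prod}), (\ref{bjs}), and Theorem \ref{rule}. Let $X^0$ and $Y^0$ be the sets of $J$-highest elements. They are Presburger sets by Lemma \ref{powers}. By (C2), their fibers over each $(u,v,\alpha)$ have the same finite cardinality. Theorem \ref{ch} now provides a piecewise affine bijection $\Phi^0:X^0\to Y^0$ which preserves $u$, $v$, and $\alpha$. By (C1), it extends uniquely to an isomorphism of crystal graphs $\Phi:X\to Y$. This gives bijections satisfying (1) and (3).

In order to prove (2), take a word as in (C3). Given $z_0\in X$, define
\[a_i:=\varepsilon_{r_i}(z_{i-1})\,,\qquad z_i:=e_{r_i}^{a_i}(z_{i-1})\qquad(i=1,\ldots,l)\,.\]
By Lemma \ref{powers} and (\ref{tensor}), all $a_i$ and $z_i$ are piecewise affine functions of $z_0$. We have $z_l\in X^0$, and $\Phi(z_0)$ is the unique $y\in Y$ satisfying
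\[\widetilde e_{r_l}^{\,a_l}\cdots\widetilde e_{r_1}^{\,a_1}(y)=\Phi^0(z_l)\,.\]
As $l\le\binom k2$ is fixed, Lemma \ref{powers} shows that this is a first order condition on $(z_0,y)$. So the graph of $\Phi$ is a Presburger set.

Finally, in the situation of (4) we have $J=\{1,\ldots,k-1\}$. Consider the two maps from $X$ to SSYT which send $(R,R')$ to $\widetilde Q(R*R')$ and to the Schensted product of $\widetilde Q(R)$ and $\widetilde Q(R')$. Both preserve weights and commute with all $e_r$ and $f_r$. Hence both send a $J$-highest pair of weight $\alpha$ to the only $J$-highest tableau of this weight, namely the one with $\alpha_i$ letters $i$ in row $i$. They thus agree at one element of each component, and therefore everywhere.
\end{proof}

In particular, the structure constants can be read off from rc-graphs alone. Let $R_{\rm bot}(w)$ be the rc-graph for $w$ whose rows are left justified.

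\begin{cor}
There is a subset ${\mathcal Y}_k$ of $\cR_k\times\cR_k$, defined by a finite Boolean combination of linear inequalities and congruences, such that for all $u,v,w\in S^{(k)}$ we have
\[c_{uv}^w=\bigl|\setp{(R,R')\in{\mathcal Y}_k\cap(\cR(u)\times\cR(v))}{x^Rx^{R'}=x^{{\rm code}(w)}}\bigr|\,.\]
\end{cor}
\begin{proof}
Let ${\mathcal Y}_k$ consist of the pairs for which $R*R'$ is left justified. It is a Presburger set by Theorem \ref{ins} (2). The only left justified rc-graph with monomial $x^{{\rm code}(w)}$ is $R_{\rm bot}(w)$. So the pairs being counted are in bijection with $\cQ(u,v,w)$.
\end{proof}

\begin{rem}
(1) For fixed $k$, the insertion and its inverse are computed by a bounded number of additions, subtractions, comparisons, and divisions by constants, no matter how many crosses the rc-graphs have. By using the least possible $k$ for each pair $u,v$, one obtains an insertion for all pairs of rc-graphs.

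(2) The data in Theorems \ref{rule} and \ref{ins} are computable from $k$. Indeed, with $n:=\max(w_1,\ldots,w_k)$, Poincar\'e duality on the variety of flags $V_1\subset\ldots\subset V_k\subset\bC^n$ gives
\[c_{uv}^w=\sum_{\sigma\in S_k}{\rm sgn}(\sigma)\,\bigl[x^{\sigma\rho}(x_1\cdots x_k)^{n-k}\bigr]\;\fs_u\,\fs_v\,\fs_{w^\vee}\,.\]
By (\ref{bjs}) and Lemma \ref{pres}, each coefficient on the right counts the points in the fibers of an explicit Presburger set. Hence the generating function of the $c_{uv}^w$ is a rational function which can be computed, cf. \cite{woo}. The same is true for the generating function of any proposed list of faces and shifts. We can thus test such lists one after another, and Theorem \ref{rule} guarantees that the search ends. Since Presburger arithmetic is decidable, we can then test formulas for the graph of $\Phi^0$ in the same way.

(3) It would be very interesting to replace this search by a combinatorial description of the faces $F_s$, and to choose $\Phi^0$ by one rule valid for all $k$.
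\end{rem}

\end{document}
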